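\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\su}{\subseteq}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\DHJ}{\operatorname{DHJ}}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}

\begin{document}
\title[Density Hales--Jewett numbers]{Density Hales--Jewett numbers are not Ackermannian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the density Hales--Jewett numbers have a primitive recursive upper bound. The same follows for the multidimensional Szemer\'edi theorem. The general bounds known so far for both theorems were of Ackermann type.
\end{abstract}

\maketitle

\section{Introduction}

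\begin{definition}
Let $[k]=\{1,\dots,k\}$; its elements are \emph{letters}.
\begin{enumerate}
\item An \emph{$s$-frame} in $[k]^n$ is a word $\sigma\in([k]\cup\{x_1,\dots,x_s\})^n$. For any word $u$ of length $s$, $\sigma(u)$ is obtained by substituting $u_i$ for each $x_i$.
\item An $s$-frame is an \emph{$s$-subspace} if all its variables occur, and their first occurrences come in the order $x_1,\dots,x_s$. A set $A\su[k]^n$ \emph{contains} $\sigma$ if $\sigma(u)\in A$ for all $u\in[k]^s$.
\end{enumerate}
\end{definition}

\begin{theorem}[Furstenberg and Katznelson \cite{FK}]\label{FK}
For all $k,d,p$ there is a least number $\DHJ(k,d,p)$ such that, for $n\ge \DHJ(k,d,p)$, every $A\su[k]^n$ with $|A|\ge k^n/p$ contains a $d$-subspace.
\end{theorem}

The original proof gives no bound. The proofs of Polymath \cite{Poly} and of Dodos, Kanellopoulos and Tyros \cite{DKT} give bounds which climb the Ackermann hierarchy as $k$ grows, even for $d=1$. For the coloring version of the theorem, Shelah \cite{Sh} replaced bounds of this kind by primitive recursive ones in 1988. Whether this can be done for the density version has, to our knowledge, remained open (see \cite{DK}). We show that it can.

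\begin{theorem}\label{main}
$\DHJ(k,d,p)$ is bounded by a primitive recursive function of $k$, $d$ and $p$.
\end{theorem}

The multidimensional Szemer\'edi theorem inherits such a bound, uniformly in the dimension and the pattern (Corollary \ref{Sz}). Our proof does not assume Theorem \ref{FK}. The only result it quotes is the following one (see also \cite[Chapter 2]{DK}).

\begin{theorem}[Graham and Rothschild \cite{GR}; bound by Shelah \cite{Sh}]\label{GR}
There is a primitive recursive function $N=N(k,s,m,r)$ such that for $s\le m$ and every $r$-coloring of the $s$-subspaces of $[k]^N$, there is an $m$-subspace $\theta$ for which $\theta(\sigma)$ has the same color for all $s$-subspaces $\sigma$ of $[k]^m$.
\end{theorem}

The earlier bounds are Ackermannian because the proof for $k$ letters iterates the theorem for $k-1$ letters. We do not argue by induction on $k$. We replace $A$ by a random set, and for each set $S$ of pairs of letters we arrange that parallel subspaces which differ by $S$ see almost independent parts of it. The sets $S$ are treated from larger to smaller. Independence for the larger sets makes a step for $S$ cheap, and it survives the step (Claim \ref{select}). An energy argument bounds the number of steps (Claim \ref{stop}). So no $S$ has to be treated twice.

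\section{The upper bound}

All probability spaces are finite and $\|\cdot\|$ is the $L^2$ norm. Two laws are \emph{within $\eta$} if their total variation distance is at most $\eta$; the expectations of a $[0,1]$-valued function then differ by at most $\eta$. The number $k$ counts as an argument of every function that we call primitive recursive. We write $H^{(T)}$ for the $T$-th iterate of $H$, and $a^i$ for the letter $a$ repeated $i$ times. Words that are too short are padded on the right with the letter $1$.

\subsection{Systems}

\begin{claim}\label{bessel}
Let $y_1,\dots,y_l$ be random variables which are conditionally independent given $y_0$, and let $|g|\le M$. Then
\[
\sum_{j=1}^l\big\|\E[g\mid y_0,y_j]-\E[g\mid y_0]\big\|^2\le M^2 .
\]
\end{claim}

\begin{proof}
The differences $g_j$ in this sum are pairwise orthogonal, and $\E[gg_j]=\|g_j\|^2$. Hence $\sum\|g_j\|^2=\E[g\sum g_j]\le M(\sum\|g_j\|^2)^{1/2}$.
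\end{proof}

Let $\Omega$ be a probability space and $Y$ a function on $\Omega\times[k]^n$. We regard $Y(w)=Y(\cdot,w)$ as a random variable. For an $s$-subspace $\sigma$, let $Y[\sigma]$ be the random array $(Y(\sigma(u)))_{u\in[k]^s}$.

\begin{claim}\label{stat}
There is a primitive recursive $N=N(m,r,p)$ with the following property. If a function $Y$ on $\Omega\times[k]^N$ takes values in a given set of size $r$, then there are an $m$-subspace $\theta$ and laws $\kappa_0,\dots,\kappa_m$ such that $Y[\theta(\sigma)]$ has law within $1/p$ of $\kappa_s$, for all $s\le m$ and all $s$-subspaces $\sigma$ of $[k]^m$. The sequence $(\kappa_s)$ comes from a list of primitive recursive length which does not depend on $Y$.
\end{claim}

\begin{proof}
Fix a $1/p$-net of laws of arrays indexed by $[k]^m$. Color each $m$-subspace by a member of the net close to the law of $Y$ on it. Take a monochromatic $2m$-subspace and set its last $m$ variables to $1$. For an $s$-subspace $\sigma$ of $[k]^m$, the word $\sigma x_{s+1}\dots x_m$ is an $m$-subspace of $[k]^{2m}$. So a fixed marginal of the common color serves as $\kappa_s$.
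\end{proof}

A \emph{system} of dimension $n$ is a function $X:\Omega\times[k]^n\to\{0,1\}$. A \emph{shift} is a nonempty set of ordered pairs of distinct letters. Two frames are \emph{parallel} if they have the same variables in the same positions, and then we put
\[
\Delta(\sigma,\sigma')=\{(\sigma_i,\sigma'_i):\sigma_i\ne\sigma'_i\}.
\]

\begin{definition}
Let $\F$ be a family of shifts. A system $X$ of dimension $n$ is \emph{$\F$-regular} if there are laws $\kappa_0,\dots,\kappa_n$ such that for all $s\le n$:
\begin{enumerate}
\item the law of $X[\sigma]$ is within $1/n$ of $\kappa_s$ for every $s$-subspace $\sigma$;
\item the law of $(X[\sigma],X[\sigma'])$ is within $1/n$ of $\kappa_s\otimes\kappa_s$ for all parallel $s$-subspaces with $\Delta(\sigma,\sigma')\in\F$.
\end{enumerate}
\end{definition}

\begin{claim}\label{indep}
There is a primitive recursive $n_0(d,p)$ with the following property. Let $X$ be $\F$-regular of dimension $n\ge n_0$, where $\F$ contains all one-element shifts, and let $\E X(w)\ge1/p$ for all $w$. Then $\PP(X[\theta]\equiv1)\ge\frac12p^{-k^d}$ for every $d$-subspace $\theta$.
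\end{claim}

\begin{proof}
Write $\kappa(F)$ for the expectation of $F$ under $\kappa$. If $F$ is a function of arrays on $[k]^s$, let $F^a$ be the function of arrays on $[k]^{s+1}$ which applies $F$ to the face with first letter $a$. Let $e_l$ be the supremum of
\[
\Big|\kappa_{s+1}\Big(\prod_{a\in L}F_a^a\Big)-\prod_{a\in L}\kappa_s(F_a)\Big|
\]
over $s\le n/2-l$, sets $L$ of $l$ letters and $[0,1]$-valued functions $F_a$. Then $e_1\le2/n$.

To estimate $e_{l+1}$, let $s\le n/2-l-1$, $|L|=l$ and $b\notin L$. Put $t=\lfloor n/2\rfloor$, $\mu=\prod_{a\in L}\kappa_s(F_a)$ and
\[
Z_j=\prod_{a\in L}F_a(X[a^jb^{t-j}x_1\dots x_s])\qquad(1\le j\le t).
\]
Then $|\E Z_j-\mu|\le e_l+1/n$. For $j<j'$, regard positions $1,\dots,j$ as one variable and positions $j+1,\dots,j'$ as another. This shows that $\E Z_jZ_{j'}$ differs by at most $e_l+1/n$ from $\prod_{a\in L}\kappa_{s+1}(F_a^bF_a^a)$. By regularity the latter differs from $\mu^2$ by at most $2l/n$. So the average $Z$ of the $Z_j$ satisfies $\|Z-\mu\|^2\le3e_l+(2k+6)/n$.

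For each $j$, the number $\E[F_b(X[b^tx_1\dots x_s])Z_j]$ differs by at most $1/n$ from $\kappa_{s+1}(\prod_{a\in L\cup\{b\}}F_a^a)$. Averaging over $j$ gives
\[
e_{l+1}\le 2/n+\sqrt{3e_l+(2k+6)/n}.
\]
Thus $e_k$ tends to $0$ at an explicit elementary rate. The probability $\pi_s$ of the all-one array under $\kappa_s$ satisfies $\pi_0\ge1/p-1/n$, and $\pi_{s+1}\ge\pi_s^k-e_k$ for $s\le n/2-k$. The claim follows.
\end{proof}

A \emph{derivation} of dimension $m$ from $\Omega\times[k]^n$ is a probability space $\Omega'$ together with a map $\omega'\mapsto(\omega,\theta)$, where $\omega\in\Omega$ and $\theta$ is an $m$-subspace of $[k]^n$. The map need not preserve measure. A function $g$ of $\omega$ and of a word or frame pulls back by $g(\omega',\sigma)=g(\omega,\theta(\sigma))$, and we keep its name. Derivations compose.

A \emph{restriction} is a derivation which keeps $\omega$ and its law, and takes $\theta$ to be fixed, or random and independent of $\omega$. Restrictions preserve $\F$-regularity, with the same laws $\kappa_s$. In particular we may always lower the dimension.

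\subsection{One step}

From here to the end of Claim \ref{stage}, fix a shift
\[
S=\{(a_1,b_1),\dots,(a_q,b_q)\}
\]
and a family $\F$ \emph{which contains all shifts that properly contain $S$}. No bound will depend on $S$ or $\F$.

Call two letters equivalent if they are connected in the undirected graph formed by $S$. Let $\bar\sigma$ be obtained from $\sigma$ by replacing each letter by the least equivalent one. A function $K(\omega,\sigma)$ of frames is \emph{invariant} if $K(\omega,\sigma)=K(\omega,\bar\sigma)$. Pull-backs of invariant functions are invariant.

\begin{definition}
A derivation from a system $X$ is \emph{split} if $\Omega'$ is a product $\Omega_0\times I$ of probability spaces and:
\begin{enumerate}
\item $\omega$ and $\bar\theta$ depend only on the coordinate $\omega_0\in\Omega_0$;
\item for each fixed $\omega_0$, the pull-back of $X$ is an $\F$-regular system over $I$, with laws $\kappa_s$ that do not depend on $\omega_0$.
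\end{enumerate}
\end{definition}

After a split derivation $X$ is $\F$-regular, and a function which was invariant beforehand does not depend on the coordinate in $I$. A split derivation stays split if it is preceded by any derivation, or followed by restriction to a fixed subspace.

\begin{claim}\label{select}
There is a primitive recursive $n=n(m)$ with the following property. Let $X$ be $\F$-regular of dimension $n$, and let $\phi:\Omega\times[k]^n\to[0,1]$ satisfy $\E\phi(w)\ge\alpha$ for all $w$. Then there is a split derivation of dimension $m$ after which $\E\phi(w)\ge\alpha-1/m$ for all $w$.
\end{claim}

\begin{proof}
Let $\eps=1/(5m)$. Take $N=N(m,2,4m)$ from Claim \ref{stat}, and let $R$ be the number of possible outcomes $(\theta,(\kappa_s))$ there. Put
\[
\rho=\tfrac12\eps^{k^N},\qquad \delta=\tfrac12\big(\eps\rho/(2R)\big)^2 .
\]
Let $N_1\ge N$ be at least $n_0(N,5m)$ of Claim \ref{indep} for all alphabets of size at most $k$. Let $t$ be an even number, large in terms of the preceding ones, as specified in Steps 2 and 3. Put $\ell=qt+N_1+q$ and $n_1=\ell(\lceil1/\delta\rceil+1)$.

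Round $\phi$ down to a multiple of $\eps$, so that $\E\phi(w)\ge\alpha-\eps$. Choose $n\ge n_1$ by Claim \ref{stat}, and restrict to an $n_1$-subspace in which the laws of $(X,\phi)$ on any two subspaces of equal dimension are within $\delta$. The errors in the regularity of $X$ remain at most $1/n\le1/t$.

\smallskip
\emph{Step 1: replacing $\phi$ by a function of $X$.}
For $z\in[k]^j$ let
\[
e(z)=\big\|\phi(z)-\E\big[\phi(z)\mid X[x_1\dots x_j]\big]\big\|^2 .
\]
Start from the empty word, and replace $z$ by $zy$ as long as some $y\in[k]^\ell$ has $e(zy)<e(z)-\delta$. This stops at some $z\in[k]^j$ with $j+\ell\le n_1$. Write the conditional expectation above as $\Psi(X[x_1\dots x_j])$ with $0\le\Psi\le1$, and put $\psi(y)=\Psi(X[x_1\dots x_jy])$ for $y\in[k]^\ell$. Then
\[
\|\phi(zy)-\psi(y)\|^2\le e(z)+\delta\le e(zy)+2\delta .
\]
Let $\mathcal X$ be the algebra generated by $X[x_1\dots x_{j+\ell}]$. By Pythagoras' theorem,
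\begin{equation}\label{predict}
\big\|\E[\phi(zy)\mid\mathcal X]-\psi(y)\big\|\le\sqrt{2\delta}=\eps\rho/(2R).
\end{equation}
In particular $\E\psi(y)\ge\alpha-2\eps$.

\smallskip
\emph{Step 2: averaging along $S$.}
Put $a=a_1\dots a_q$, $b=b_1\dots b_q$ and
\[
c_i=b_1^{\,i}a_1^{\,t-i}\dots b_q^{\,i}a_q^{\,t-i},\qquad
f(w)=\frac1t\sum_{i=1}^t\psi(c_iw)\quad(w\in[k]^{N_1+q}).
\]
Suppose $\Delta(w,w')\su S$ and $i<i'$. Then $c_iw=\theta(a)$ and $c_{i'}w'=\theta(b)$ for some $q$-subspace $\theta$. So $\E\psi(c_iw)\psi(c_{i'}w')$ differs by at most $1/n$ from a constant determined by $\kappa_{j+q}$. Let $f^-$ and $f^+$ be the averages over $i\le t/2$ and over $i>t/2$. Expanding the square gives $\|f^-(w)-f^+(w')\|^2\le8/t$. Using this for $(w,w')$, $(w,w)$ and $(w',w')$, we get $\|f(w)-f(w')\|\le6/\sqrt t$. Changing one letter at a time, we obtain for every $w$
\[
\|f(w)-f(\bar w)\|\le6k(N_1+q)/\sqrt t .
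\]

For a threshold $\beta$, let $Y(w)$ be the indicator of $f(w)\ge\beta$. By averaging over $\beta\in[\alpha-4\eps,\alpha-3\eps]$ we can choose $\beta$ in this interval so that
\[
\PP\big(Y(w)\ne Y(\bar w)\text{ for some }w\big)\le\eta:=\frac{6k(N_1+q)k^{N_1+q}}{\eps\sqrt t}.
\]
We require $\eta\le\rho/4$ and $\eta+1/t\le1/N_1$. Since $\E f(w)\ge\beta+\eps$, we have $\E Y(w)\ge\eps$.

Let $L$ be the set of least letters of the equivalence classes. Consider $Y(wa)$, $w\in L^{N_1}$, as a system over the alphabet $L$. The array $Y[\sigma a]$ is a fixed function of $X$ on the subspace made of $j+qt$ new variables followed by $\sigma a$. So the first condition of regularity holds. If $\sigma,\sigma'$ are distinct parallel subspaces of $L^{N_1}$, then $\Delta(\sigma a,\sigma'b)$ properly contains $S$, and so belongs to $\F$. Moreover $Y[\sigma'b]=Y[\sigma'a]$ except with probability $\eta$. Thus this system is regular for all shifts over $L$.

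Write $w^*=w1^{N_1-N}a$ for $w$ of length $N$. By Claim \ref{indep}, with probability at least $\rho$ we have $Y(w^*)=1$ for all $w\in L^N$. So with probability at least $3\rho/4$,
\begin{equation}\label{large}
f(w^*)\ge\beta\quad\text{for all }w\in[k]^N .
\end{equation}

\smallskip
\emph{Step 3: independence holds for almost every $\omega$.}
For fixed $\omega$, define a system over the uniform space $I=[t]$ by
\[
X_\omega(i,w)=X(\omega,zc_iw^*)\qquad(w\in[k]^N).
\]
Let $\sigma,\sigma'$ be parallel $s$-subspaces of $[k]^N$ with $\Delta(\sigma,\sigma')\in\F$, and let $P,P'$ be arrays. Let $U_i$ and $U_i'$ be the indicators of $X[zc_i\sigma^*]=P$ and of $X[zc_i\sigma'^*]=P'$. Subtract from each its average over $i$, obtaining $V_i$ and $V'_i$. The covariance of the two events in $X_\omega$ is $C(\omega)=\frac1t\sum_iV_iV'_i$.

For $i\neq i'$, the number $\E U_iU_{i'}$ differs by at most $1/n$ from a constant determined by $\kappa_{q+s}$. Hence $|\E V_iV_{i'}|\le4/n+3/t$. Now replace $c_i$ by $qt$ new variables. This exhibits the vectors $(V_i)$ and $(V'_i)$ as functions of $X$ on two parallel subspaces with difference in $\F$. Their joint law is therefore within $3/n$ of the product of their laws, and
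\[
\E C^2=\frac1{t^2}\sum_{i,i'}\E[V_iV_{i'}V'_iV'_{i'}]\le\frac1t+\frac6n+\frac4n+\frac3t\le\frac{14}t .
\]
The number of choices of $\sigma,\sigma',P,P'$ is bounded in terms of $k$ and $N$. By Chebyshev's inequality we can take $t$ so large that, with probability at least $1-\rho/4$, the following holds for all such $\sigma,\sigma'$: the law of $(X_\omega[\sigma],X_\omega[\sigma'])$ is within $1/(2m)$ of the product of its marginals.

\smallskip
\emph{Step 4: the derivation.}
The last event and \eqref{large} both lie in $\mathcal X$, and they hold together with probability at least $\rho/2$. Where they hold, apply Claim \ref{stat} to $X_\omega$, letting the outcome depend only on $X_\omega$. Some outcome $(\theta,(\kappa'_s))$ occurs on an event $\Omega_0\in\mathcal X$ of probability at least $\rho/(2R)$. Give $\Omega_0$ the conditional measure, and map $(\omega,i)\in\Omega_0\times I$ to $(\omega,zc_i\theta^*)$.

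The word $\overline{c_i}$ does not depend on $i$. For $\omega\in\Omega_0$, the restriction of $X_\omega$ to $\theta$ is $\F$-regular with laws $\kappa'_s$, since $\frac1{2m}+\frac2{4m}=\frac1m$. So the derivation is split. By \eqref{predict} and \eqref{large}, the new expectation of $\phi(w)$ is at least $\beta-\eps\ge\alpha-5\eps$ for every $w$.
\end{proof}

\subsection{The number of steps}

We now fix $s$ as well, and all frames are $s$-frames. Let $\Gamma=[k]\cup\{x_1,\dots,x_s\}\cup S$. For $\tau\in\Gamma^n$, let $\tau^-$ and $\tau^+$ be the frames obtained by replacing each pair from $S$ by its first and by its second letter, respectively. Call $\tau$ \emph{full} if all $s+q$ symbols of $\Gamma\setminus[k]$ occur in it. The full words are exactly the words $\theta(\pi)$, where $\theta$ is an $(s+q)$-subspace and $\pi$ is an ordering of these symbols.

Frames $\sigma_1,\dots,\sigma_t$ form a \emph{$t$-chain} if for all $i<i'$ we have $(\sigma_i,\sigma_{i'})=(\tau^-,\tau^+)$ for some full $\tau$. An invariant function is constant along a chain.

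Functions other than $X$ and $\phi$ may now depend on an extra random index $\xi$. It is independent of $\omega$, it is untouched by derivations, and expectations and norms include it.

Given $u_0\in[k]^s$ and $J\su[k]^s$, call a function $g(\xi,\omega,w)$ \emph{$(M,\delta)$-reducible} if there are a further independent index $\zeta$, an invariant function $K(\zeta,\xi,\omega,\sigma)$ with $|K|\le M$, and functions $g_u(\zeta,\xi,\omega,w)$ with $|g_u|\le1$, such that
\begin{equation}\label{red}
\Big|g(\sigma(u_0))-\E_\zeta\Big[K(\sigma)\prod_{u\in J}g_u(\sigma(u))\Big]\Big|\le\delta
\end{equation}
for all $\xi$, $\omega$ and all frames $\sigma$. Being pointwise, this property survives every derivation. The sum of an $(M,\delta)$-reducible and an $(M',\delta')$-reducible function is $(M+M',\delta+\delta')$-reducible: mix the two indices in the ratio $M:M'$ and rescale the functions $K$.

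\begin{claim}\label{dual}
There is a primitive recursive $n=n(m)$ with the following property. Let $s\le m$, $1\le M\le m$, $0<\eps\le1$ and $\beta\ge-1$. In dimension $n$, let $0\le\phi\le1$, $|r|\le M$ and $|f_u|\le1$ for $u\in J$. Suppose $\E[\phi(w)-\eps r(w)^2]\ge\beta$ for all $w$, and put
\[
R(\sigma)=r(\sigma(u_0))\prod_{u\in J}f_u(\sigma(u)).
\]
Then one of the following holds.
\begin{enumerate}
\item After restriction to a fixed $m$-subspace, $\E R(\tau^-)R(\tau^+)\le\eps^2/8$ for all full $\tau$.
\item After restriction to a random $m$-subspace, there is an $(M,1/m)$-reducible function $D$ with $|D|\le M$ such that for all $w$,
\[
\E[\phi(w)-\eps(r(w)-D(w))^2]\ge\beta+\eps^6/128-1/m .
\]
\end{enumerate}
\end{claim}

\begin{proof}
Let $l$ be large in terms of $k$ and $m$, as specified at the end. Color an $(s+q)$-subspace $\theta$ by an ordering $\pi$ for which $\tau=\theta(\pi)$ violates the inequality in (1), and by $0$ if there is none. By Theorem \ref{GR}, restrict to a monochromatic subspace of dimension $s+q+lm$. If its color is $0$ we have (1). Suppose that its color is $\pi$.

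Let $\tau=\pi\tau_1\dots\tau_l$, with the blocks $\tau_j$ independent and uniform in $\Gamma^m$. Put $\sigma=\tau^-$ and $w=\sigma(u_0)$, with corresponding blocks $\sigma_j$ and $w_j$. Define
\begin{gather*}
K_0(\sigma)=\E[R(\tau^+)\mid\xi,\omega,\sigma],\qquad
G(\sigma)=K_0(\sigma)\prod_{u\in J}f_u(\sigma(u)),\\
D_0(w)=\E[G(\sigma)\mid\xi,\omega,w].
\end{gather*}
Then $\E[r(w)D_0(w)]=\E[R(\tau^-)R(\tau^+)]>\eps^2/8$. The hypothesis gives $\E r^2\le2/\eps$ at every fixed word, so $\E D_0^2\le\E R(\tau^+)^2\le2/\eps$. With $\gamma=\eps^3/16$ and $h=\phi(w)-\eps(r(w)-\gamma D_0(w))^2$, it follows that
\begin{equation}\label{gain}
\E h\ge\beta+\eps^6/128,\qquad |h|\le4M^2 .
\end{equation}

Apply Claim \ref{bessel} three times: to $G$ and the blocks $\sigma_j$, given $(\xi,\omega,w)$; to $R(\tau^+)$ and the blocks $\tau_j$, given $(\xi,\omega,\sigma)$; and to $h$ and the blocks $w_j$, given nothing. For some $j$ all three terms are at most $18M^4/l$. Fix this $j$, and mark the part of a word outside block $j$ by ${}^\circ$. Block $j$ is independent of $(\xi,\omega,\tau^\circ)$, and each of its possible values has probability at least $|\Gamma|^{-m}$. Put $\nu=(18M^4|\Gamma|^m/l)^{1/2}$. Then for every frame $\rho$ in $[k]^m$, every $\upsilon\in\Gamma^m$ and every $y\in[k]^m$,
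\begin{gather}
\big\|D_0(\rho(u_0),w^\circ)-\E[G(\rho,\sigma^\circ)\mid\xi,\omega,w^\circ]\big\|\le\nu,\label{b1}\\
\big\|K_0(\upsilon^-,\sigma^\circ)-\E[R(\upsilon^+,(\tau^\circ)^+)\mid\xi,\omega,\sigma^\circ]\big\|\le\nu,\label{b2}\\
\E[h\mid w_j=y]\ge\E h-\nu.\label{b3}
\end{gather}
Using \eqref{b2} for $\upsilon$ and for $\upsilon^+$ gives $\|K_0(\upsilon^-,\sigma^\circ)-K_0(\upsilon^+,\sigma^\circ)\|\le2\nu$. Hence $\|K_0(\rho,\sigma^\circ)-K_0(\bar\rho,\sigma^\circ)\|\le2km\nu$. By \eqref{b1}, the difference
\begin{equation}\label{diff}
D_0(\rho(u_0),w^\circ)-\E\Big[K_0(\bar\rho,\sigma^\circ)\prod_{u\in J}f_u(\rho(u),\sigma^\circ(u))\Bigm|\xi,\omega,w^\circ\Big]
\end{equation}
has norm at most $3km\nu$. Call $(\xi,\omega,w^\circ)$ \emph{bad} if \eqref{diff} exceeds $1/m$ in absolute value for some $\rho$. This has probability at most $\nu'=|\Gamma|^m(3km^2\nu)^2$.

Restrict to the random subspace which has $m$ distinct variables in block $j$ and the letters $w^\circ$ elsewhere. Put $D(y)=\gamma D_0(y,w^\circ)$, except that $D=0$ at bad triples.

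To see that $D$ is reducible, let $\zeta$ consist of one sample from the conditional law of $\sigma^\circ$ for each possible value of $w^\circ$. Then $\zeta$ is independent of $(\xi,\omega,w^\circ)$. Take $\sigma^\circ$ to be the sample belonging to $w^\circ$, and put
\[
K(\rho)=\gamma K_0(\bar\rho,\sigma^\circ),\qquad g_u(y)=f_u(y,\sigma^\circ(u)),
\]
again with $K=0$ at bad triples. The function $K$ is invariant, and \eqref{red} holds for $D$ with $\delta=1/m$.

Finally, by \eqref{gain} and \eqref{b3}, the expectation in (2) is at least $\beta+\eps^6/128-\nu-4M^2\nu'$. Choose $l$ so that $\nu+4M^2\nu'\le1/m$.
\end{proof}

Let $H(m)\ge m$ be an increasing primitive recursive function which dominates the functions $n(m)$ of Claims \ref{select} and \ref{dual}. The point of the next claim is that the number $T$ of iterations does not depend on $m$.

\begin{claim}\label{stop}
There is a primitive recursive $T(j,p)\ge p$ with the following property. Let $J\su[k]^s$, $p\ge2$, $\eps=1/p$ and $T=T(|J|,p)$. Let $m\ge\max(s,T)$ and $t\ge T$. Suppose that $X$ is $\F$-regular of dimension $H^{(T)}(m)$, that $0\le\phi\le1$ and $\E\phi(w)\ge\alpha\ge0$ for all $w$, and that $|f_u|\le1$ for $u\in J$.

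Then there is a split derivation of dimension $m$ after which $\E\phi(w)\ge\alpha-2\eps$ for all $w$, and every $t$-chain satisfies
\[
\big\|\Phi-\E[\Phi\mid\xi,\omega_0]\big\|\le\eps,\qquad\text{where }\
\Phi=\frac1t\sum_{i=1}^t\prod_{u\in J}f_u(\sigma_i(u)).
\]
\end{claim}

\begin{proof}
We use induction on $|J|$. If $J=\emptyset$ then $\Phi=1$, and Claim \ref{select} allows $T(0,p)=p$. Otherwise fix $u_0\in J$ and let $J'=J\setminus\{u_0\}$. Reducibility will refer to $u_0$ and $J'$. Put
\begin{gather*}
L=512p^6,\qquad M=2^L,\qquad p'=2048p^6(1+M^2),\\
T'=T(|J'|,p'),\qquad T=(L+1)(T'+1).
\end{gather*}
This defines a primitive recursive function, since only the fixed map $p\mapsto p'$ is iterated in the second argument. Note that $m,t\ge p'$.

We proceed in rounds $v=0,1,\dots,L$. Round $v$ starts with a derived $\F$-regular system of dimension $H^{((L+1-v)(T'+1))}(m)$ and a function $r$. We require that $|r|\le2^v$, that $f_{u_0}-r$ is $(2^v,v/m)$-reducible, and that
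\begin{equation}\label{pot}
\E[\phi(w)-\eps r(w)^2]\ge\alpha-\eps+v\eps^6/256\quad\text{for all }w .
\end{equation}
For $v=0$ take $r=f_{u_0}$.

In round $v$, let $\zeta$, $K$ and $g_u$ witness the reducibility. Apply the induction hypothesis to $J'$ and $p'$, with the index $(\xi,\zeta)$, the functions $f_ug_u$ and the $[0,1]$-valued function
\[
\phi'=\frac{\phi-\eps\E_\xi r^2+M^2}{1+M^2}.
\]
This uses $T'$ iterations of $H$. It lowers the bound in \eqref{pot} by at most $2(1+M^2)/p'=\eps^6/1024$, so that bound stays above $\alpha-2\eps\ge-1$. Next apply Claim \ref{dual} to $r$ and $J'$, with $2^v$ in place of $M$. This uses one more iteration of $H$.

If its second alternative holds, replace $r$ by $r-D$. As $1/m\le\eps^6/1024$, the requirements hold for $v+1$. This cannot happen for $v=L$, because the left side of \eqref{pot} is at most $1$.

So in some round the first alternative holds. Stop there and restrict to a fixed $m$-subspace. The composite derivation is split, and $\E\phi(w)\ge\alpha-2\eps$. Consider a $t$-chain, and let $\Phi_R$ and $\Phi'$ be the averages along it of $R(\sigma)$ and of $\prod_{u\in J'}(f_ug_u)(\sigma(u))$. By \eqref{red} and the invariance of $K$,
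\[
\big|\Phi-\Phi_R-\E_\zeta[K(\sigma_1)\Phi']\big|\le L/m\le\eps/4 .
\]
The first alternative gives $\|\Phi_R\|^2\le\eps^2/8+M^2/t\le\eps^2/4$. By the induction hypothesis, $\E_\zeta[K(\sigma_1)\Phi']$ is at $L^2$ distance at most $M/p'\le\eps/4$ from
\[
\E_\zeta\big[K(\sigma_1)\,\E[\Phi'\mid\zeta,\xi,\omega_0]\big].
\]
This is a function of $(\xi,\omega_0)$ alone, because $K$ was invariant before the last split derivation. It is at distance at most $\eps$ from $\Phi$, and $\E[\Phi\mid\xi,\omega_0]$ is at least as close.
\end{proof}

\subsection{Conclusion}

\begin{claim}\label{stage}
There is a primitive recursive $G(m)\ge m$ with the following property. Let $X$ be $\F$-regular of dimension $G(m)$, with $\E X(w)\ge\alpha\ge0$ for all $w$. Then there is a derivation of dimension $m$ after which $X$ is $(\F\cup\{S\})$-regular and $\E X(w)\ge\alpha-1/m$ for all $w$.
\end{claim}

\begin{proof}
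Put
\[
s=m,\quad Q=2^{k^s},\quad p=8mQ^3,\quad t=T(k^s,p),\quad m_1=2t(s+k^2),
\]
and $G(m)=H^{(t)}(m_1)$. Let $\xi$ be a uniformly random subset of $[k]^s$. Let $f_u=(-1)^X$ if $u\in\xi$, and $f_u=1$ otherwise. Then $\prod_uf_u(\sigma(u))=F_\xi(X[\sigma])$, where $F_\xi$ runs over the $Q$ characters of $\{0,1\}^{[k]^s}$. Apply Claim \ref{stop} with $J=[k]^s$, $\phi=X$ and output dimension $m_1$. The loss in $\E X(w)$ is at most $2/p\le1/m$.

For fixed $\xi$, let $\Phi_\xi$ be the average of $F_\xi(X[\sigma_i])$ along a $t$-chain of subspaces. As the derivation is split, $\E[\Phi_\xi\mid\omega_0]$ differs from $\kappa_s(F_\xi)$ by at most $2/m_1$. Hence
\begin{equation}\label{const}
\|\Phi_\xi-\kappa_s(F_\xi)\|\le Q/p+2/m_1\le2Q/p .
\end{equation}

Let $\sigma,\sigma'$ be parallel $s$-subspaces with $\Delta(\sigma,\sigma')=S$. They are $\tau^-$ and $\tau^+$ for a full word $\tau=\theta(\pi)$. For $1\le i\le2t$, obtain $\sigma_i$ from $\pi$ by replacing each pair $(a,b)$ by $b^ia^{2t-i}$. These subspaces form a $2t$-chain in which every pair $i<i'$ has the same ordering $\pi$. So the law of $(X[\sigma_i],X[\sigma_{i'}])$ is within $2/m_1$ of that of $(X[\sigma],X[\sigma'])$. Average over $i\le t<i'$, and apply \eqref{const} to both halves of the chain. For all $\xi,\xi'$ we get
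\[
\big|\E F_\xi(X[\sigma])F_{\xi'}(X[\sigma'])-\kappa_s(F_\xi)\kappa_s(F_{\xi'})\big|\le4/m_1+4Q/p\le8Q/p .
\]
By Fourier inversion, the law of $(X[\sigma],X[\sigma'])$ is within $4Q^3/p=1/(2m)$ of $\kappa_s\otimes\kappa_s$.

Restrict to the first $m$ coordinates. Parallel $s'$-subspaces there with difference $S$ are faces of parallel $s$-subspaces of $[k]^{m_1}$ with difference $S$, obtained by appending variables. The corresponding marginal of $\kappa_s$ is within $2/m_1$ of $\kappa_{s'}$. So their joint law is within $1/(2m)+4/m_1\le1/m$ of $\kappa_{s'}\otimes\kappa_{s'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $k\ge2$. List all shifts as $S_1,\dots,S_h$, in order of non-increasing size; thus $h<2^{k^2}$. With the functions of Claims \ref{stat}, \ref{indep} and \ref{stage}, put
\[
m=\max\{d,\,n_0(d,2p),\,4ph\},\qquad m_0=G^{(h)}(m),\qquad N=N(m_0,2,m_0).
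\]
These are primitive recursive in $k,d,p$. We show that
\[
\DHJ(k,d,p)\le16p^2k^NN .
\]

Let $n$ be at least this large, and let $A\su[k]^n$ have density at least $1/p$. Apply Claim \ref{bessel} to the indicator of $A$ and $16p^2k^N$ disjoint blocks of $N$ coordinates. We find a block such that $A$ has density at least $3/(4p)$ however the letters in that block are fixed. Let $\Omega$ be the uniform space of words outside the block. The indicator of $A$ is then a system $X$ of dimension $N$ with $\E X(w)\ge3/(4p)$ for all $w$. By Claim \ref{stat} it has a $\emptyset$-regular restriction of dimension $m_0$.

Apply Claim \ref{stage} with $S=S_i$ and $\F=\{S_1,\dots,S_{i-1}\}$, for $i=1,\dots,h$ in turn. The resulting system has dimension $m$, is regular for all shifts, and has $\E X(w)\ge1/(2p)$. By Claim \ref{indep}, at some point of its probability space it equals $1$ on a $d$-subspace. At that point the system is the indicator of $A$ on an $m$-subspace of $[k]^n$. So $A$ contains a $d$-subspace.
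\end{proof}

\begin{corollary}\label{Sz}
Let $F\su[b]^e$ have $k$ points, and let $M\ge2peb\cdot\DHJ(k,1,2p)$. Every $A\su[M]^e$ with $|A|\ge M^e/p$ contains a set $y+\lambda F$, where $y\in\mathbb Z^e$ and $\lambda$ is a positive integer. Thus the multidimensional Szemer\'edi theorem holds with a bound that is primitive recursive in $e$, $b$ and $p$.
\end{corollary}

\begin{proof}
The reduction is standard. Write $F=\{v_1,\dots,v_k\}$ and $n=\DHJ(k,1,2p)$. For each $w\in[k]^n$, the proportion of $x\in[M]^e$ with $x+\sum_iv_{w_i}\in A$ is at least $1/p-ebn/M\ge1/(2p)$. So for some $x$ the set of such $w$ has density at least $1/(2p)$, and contains a $1$-subspace. Its image is $y+\lambda F$, where $\lambda$ is the number of occurrences of the variable.
\end{proof}

\section{Discussion}

\subsection{Other Ramsey and density numbers}

Some Ramsey numbers really are Ackermannian. Kanamori and McAloon \cite{KM} proved this for the regressive Ramsey numbers, and Kojman and Shelah \cite{KS} reproved it with an explicit coloring. The van der Waerden and Hales--Jewett numbers are not \cite{Sh}; see also \cite{Sh2}, where Shelah returns to the bounds for the latter. Theorem \ref{main} places the density numbers on this second side.

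For arithmetic progressions, Gowers \cite{G01} gave an elementary density bound, far smaller than ours. In higher dimensions the theorem is due to Furstenberg and Katznelson \cite{FK78}. Its first general bounds came from hypergraph regularity \cite{G07,NRS,RS}, and the regularity lemma itself needs Ackermannian bounds \cite{MS}. Good bounds are known in special cases, such as planar corners \cite{Shk,JLLOS} and lines over three letters \cite{BKLM}. We do not improve on these.

\subsection{Sources of the method}

Passing to a family of events whose laws on subspaces are made stationary by a Ramsey theorem is an idea of Furstenberg and Katznelson \cite{FK}, also used by Austin \cite{Aus}. Functions which are insensitive to an exchange of letters are central in \cite{Sh,FK,Poly}. Claim \ref{indep} is a finite form of the van der Corput argument by which weak mixing implies weak mixing of all orders \cite{Fur}. The removal of one point at a time by reducible functions, in Claims \ref{dual} and \ref{stop}, is adapted from Walsh's proof of norm convergence of ergodic averages \cite{Wal}, which extends work of Tao \cite{Tao}.

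What we add is the order in which independence is obtained, and the step of Claim \ref{select}, which both uses and preserves the independence obtained earlier.

\subsection{Problems}

The function $H$ is a composition of a bounded number of elementary functions and Graham--Rothschild bounds. It is iterated to give $G$, and $G$ is iterated to give the theorem. Our bound therefore lies two levels of iteration above Shelah's bound in Theorem \ref{GR}, and we have not tried to lower it.

\begin{problem}
\begin{enumerate}
\item Is $\DHJ(k,1,p)$ bounded by a tower of exponentials in $p$ whose height depends only on $k$?
\item Does the removal lemma for $k$-uniform hypergraphs have bounds that are primitive recursive in all parameters, including $k$?
\end{enumerate}
\end{problem}

\end{document}
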